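\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ewt}{ewt}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
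\newtheorem{setup}[theorem]{Setup}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Hurwitz--Brill--Noether theory of the Galois closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Galois closure of a simply branched degree $k$ cover of $\PP^1$ determines a principal bundle for a reductive group depending only on $k$. This bundle records the splitting types of the Tschirnhausen bundle, of all syzygy bundles, and of all resolvents. We prove that its classifying map on the Hurwitz space is smooth outside a locus whose codimension grows linearly with the genus. In this range, every irreducible component of every joint splitting locus has the expected dimension, and the conditions attached to different simple factors are transverse. The proof is infinitesimal, and applies to other finite groups and to isomonodromic deformations with Zariski dense monodromy. As an application, we prove Pflueger's conjecture on the codimension of Weierstrass strata for all semigroups of multiplicity $k$ and genus at least $k^5/2$.
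\end{abstract}

\maketitle

\section*{Introduction}

Hurwitz--Brill--Noether theory sorts the line bundles $L$ on a degree $k$ cover $\pi\colon C\to\PP^1$ by the splitting type $\vec e$ of $\pi_*L$. Its main theorem is a transversality statement. For a general cover, the map from $\Pic(C)$ to the stack of vector bundles on $\PP^1$ is smooth, so that the type $\vec e$ occurs in codimension
\[ u(\vec e)=\sum_{i,j}\max\{0,e_i-e_j-1\}, \]
see~\cite{Lar21,LLV25}, and~\cite{Agg26,BH26} for refinements at totally ramified points. Less is known about splitting conditions that force the cover itself to be special. Under a numerical hypothesis, Bud and Haburcak~\cite{BH26} construct one component of the expected dimension when the expected codimension in the Hurwitz space is at most $k-3$. One would like to control all components, and to know how different splitting conditions interact. In this paper we do both, in a range linear in the genus, for the bundles that are attached to the cover itself.

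Let $\cH_{g,k}$ be the Hurwitz space of simply branched covers of $\PP^1$ of degree $k\geq3$ and genus $g$. Such a cover has $n=2g+2k-2$ branch points, and its Galois closure $q\colon Y\to\PP^1$ has group $S_k$. Each irreducible representation $V_\lambda$ gives a vector bundle
\[ E_\lambda=(q_*\OO_Y\otimes V_\lambda)^{S_k}. \]
Castryck, Vermeulen and Zhao~\cite{CVZ23} showed that these bundles govern the scrollar invariants of $\pi$, the scrollar invariants of all its resolvents, and the syzygy bundles of the relative canonical resolution of~\cite{Sch86,CE96}. Their splitting loci include the Maroni and Casnati--Ekedahl loci. These have been studied for $k\leq5$ in~\cite{DP15}, where one also finds examples of excess dimension, and in codimension one in~\cite{Pat15,DP18}.

The $E_\lambda$ are not independent of one another. We show that they are all induced from one principal bundle $P_\pi$ for a connected reductive group $G_k$. The derived Lie algebra of $G_k$ is that of the Lie algebra generated by the transpositions in $\C[S_k]$, which Marin~\cite{Mar07} decomposed as
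\begin{equation}\label{eq:marin}
\fs_k\cong\mathfrak{sl}(V_{(k-1,1)})\times\prod_{\{\lambda,\lambda'\},\ \lambda\neq\lambda'}\mathfrak{sl}(V_\lambda)\times\prod_{\lambda=\lambda'}\mathfrak{osp}(V_\lambda).
\end{equation}
Here both products run over partitions of $k$ that are not hooks, $\lambda'$ is the conjugate of $\lambda$, and $\mathfrak{osp}$ denotes an orthogonal or a symplectic Lie algebra. We set
\[ N_k=\dim\fs_k<k! \qquad\text{and}\qquad c(g,k)=\frac{2g+2k-2}{N_k^2}-1. \]
The splitting type of $P_\pi$ is a dominant cocharacter $\mu$ of $G_k$. The locus $\cH^\mu_{g,k}$ of covers of type $\mu$ has expected codimension
\[ u(\mu)=\sum_{\alpha>0}\max\{0,\langle\alpha,\mu\rangle-1\}, \]
the sum being over the positive roots. Our main result is the following.

\begin{theoremintro}[Theorem~\ref{thm:main}]\label{intro:main}
The classifying map $\cH_{g,k}\to\Bun_{G_k}(\PP^1)$, $\pi\mapsto P_\pi$, is smooth outside a closed subset of codimension greater than $c(g,k)$. In particular, if $u(\mu)\leq c(g,k)$, then every irreducible component of $\cH^\mu_{g,k}$ is generically smooth of codimension exactly $u(\mu)$.
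\end{theoremintro}

The number $u(\mu)$ is a sum over the factors of~\eqref{eq:marin}. Thus the Maroni loci, the Casnati--Ekedahl loci and their analogues for the remaining factors all have the expected codimension in this range, and they meet transversally. The case of codimension zero gives the conjecture of Bujokas and Patel~\cite[Conjecture~A]{BP15} that a general cover of large genus has balanced syzygy bundles, see Corollary~\ref{cor:balanced}. They proved it for the first syzygy bundle, and for all of them when $g\equiv1\pmod k$.

\subsection*{Existence}
The degrees of the $E_\lambda$ are fixed by $g$ and $k$, and so is the class of $\mu$ in $\pi_1(G_k)$. We call $\mu$ \emph{admissible} if it lies in this class. In low codimension there is no other constraint.

\begin{theoremintro}[Theorem~\ref{thm:existence}]
For each $k\geq3$ there is a constant $C_k$ such that $\cH^\mu_{g,k}$ is nonempty whenever $\mu$ is admissible and $g\geq C_k(u(\mu)+1)$.
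\end{theoremintro}

\subsection*{Isomonodromic deformations}
Moving the branch points deforms $P_\pi$ isomonodromically, and this is all that the proof of Theorem~\ref{intro:main} uses. It works for every finite group generated by a conjugacy class, see Theorem~\ref{thm:finite}, and also for infinite monodromy.

\begin{theoremintro}[Theorem~\ref{thm:dense}]
Consider a logarithmic connection of rank $r\geq2$ on $\PP^1$ whose monodromy is Zariski dense in $\PGL_r$, and which has $n$ finite poles, all with non-scalar residue. The classifying map of the vector bundle underlying its universal isomonodromic deformation is smooth outside an analytic subset of codimension at least $\frac{2n}{r^2(r^2-1)}-1$.
\end{theoremintro}

The bundles underlying isomonodromic deformations were studied by Heu~\cite{Heu09}, Biswas--Heu--Hurtubise~\cite{BHH16} and Landesman--Litt~\cite{LL24}. In particular, \cite{LL24} shows that for a general cover, consecutive entries in the splitting type of $E_\lambda$ differ by at most one. We start from the first-order deformation theory used in~\cite{BHH16,LL24}: smoothness fails when some Higgs field is orthogonal to all the residues. The new step is to differentiate this Higgs field repeatedly along the locus where it exists, each time moving as few poles as possible. The derivatives span a flat subbundle of the adjoint bundle, whose degree we estimate by a determinant, in the manner of classical zero estimates. The resulting bound depends on the codimension of the locus but not on $n$, and the monodromy admits no such subbundle when $n$ is large.

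\subsection*{Weierstrass semigroups}
For a cover totally ramified at $p$, asking that a twist of $\OO_C$ lie in one of the pointed loci of~\cite{BH26} amounts to prescribing the Weierstrass semigroup $S$ of $p$. Let $\M^S_{g,1}\subseteq\M_{g,1}$ be the corresponding stratum. The effective weight $\ewt(S)$ is the number of pairs $a<b$ with $a$ a minimal generator and $b$ a gap of $S$. Pflueger~\cite{Pfl18} proved that every component of $\M^S_{g,1}$ has codimension at most $\ewt(S)$, and that some component attains this bound if $\ewt(S)<g$. We prove his Conjecture~1.5 for each multiplicity, in large genus.

\begin{theoremintro}[Theorem~\ref{thm:pflueger}]
Let $S$ be a numerical semigroup with smallest positive element $k$ and genus $g\geq k^5/2$. If $\M^S_{g,1}$ has a component of codimension less than $g$, then all its components have codimension exactly $\ewt(S)$.
\end{theoremintro}

All our bounds require the genus to be large compared to $k$, and we do not claim that they are sharp. In particular, we do not settle Pflueger's conjecture for semigroups of large multiplicity.

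\subsection*{Outline}
Section~\ref{sec:group} constructs the principal bundle and computes the degrees of the flat subbundles of its adjoint bundle. Section~\ref{sec:iso} contains the infinitesimal argument. We deduce the dimension results in Section~\ref{sec:dim} and existence in Section~\ref{sec:exist}. Section~\ref{sec:weier} treats Weierstrass semigroups.

\subsection*{Notation}
We work over $\C$, with an affine coordinate $x$ on $\PP^1$. Subbundles are saturated. A vector bundle on $\PP^1$ is \emph{balanced} if the degrees of its summands differ by at most one.

\section{The Galois closure and its structure group}\label{sec:group}

In this section we attach a principal bundle to a Galois cover, and show that a flat subbundle of its adjoint bundle is very negative unless it comes from an ideal.

We use the following facts about a connected reductive group $G$, see~\cite{Gro57,Ram83}. Every $G$-bundle on $\PP^1$ is induced from $\OO(1)$ by a unique dominant cocharacter $\mu$, called its type. The stack $\Bun_G=\Bun_G(\PP^1)$ is smooth, and its connected components are indexed by the class of $\mu$ modulo the coroot lattice. The bundles of type $\mu$ form a smooth locally closed substack of codimension $u(\mu)$. Its closure consists of the types $\nu\geq\mu$, meaning that $\nu-\mu$ is a sum of simple coroots.

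Let $\Gamma$ be a finite group and $V$ a unitary representation. For $\gamma\in\Gamma$, let $A_\gamma$ be the Hermitian endomorphism of $V$ with eigenvalues in $[0,1)$ such that $\gamma$ acts as $\exp(2\pi\sqrt{-1}A_\gamma)$. It is a polynomial in $\gamma$.

\begin{defn}\label{def:G}
Let $\cC$ be a conjugacy class that generates $\Gamma$, with elements of order $m\geq2$. We define $G\subseteq\GL(V)$ to be the subgroup generated by the cocharacters $t\mapsto t^{mA_\gamma}$ for $\gamma\in\cC$. We write $\fg$ for its Lie algebra, $\fs=[\fg,\fg]$, and $N=\dim\fs$.
\end{defn}

The group $G$ is connected and algebraic, and contains the image of $\Gamma$. Its Lie algebra is generated by the $A_\gamma$ with $\gamma\in\cC$. Since $G$ is stable under taking adjoints, it is reductive. We give $\fs$ its Killing form $\langle\ ,\ \rangle$.

\begin{setup}\label{setup:finite}
Let $q\colon Y\to\PP^1$ be a connected $\Gamma$-cover with finite branch points $b_1,\dots,b_n$, possibly also branched over $\infty$. Suppose that $n_0$ of the $b_i$ have local monodromy in $\cC$. Let $e$ be the number of remaining branch points, counting $\infty$ if it is one, and assume that their local monodromies $\gamma$ satisfy $A_\gamma\in\fg$.
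\end{setup}

Sections of $E=(q_*\OO_Y\otimes V)^\Gamma$ are equivariant holomorphic maps from $Y$ to $V$, and differentiation gives a logarithmic connection $\nabla$ on $E$. Away from the branch points, each sheet of $Y$ gives a flat frame $f\colon V\otimes\OO\to E$. Near a branch point with local coordinate $z$ and local monodromy $\gamma$, a holomorphic frame of $E$ is
\begin{equation}\label{eq:frame}
f\cdot z^{A_\gamma},\qquad\text{in which}\qquad\nabla=d+A_\gamma\frac{dz}{z}.
\end{equation}
The transition functions between these frames take values in $G$. They therefore define a $G$-bundle $P$ with a logarithmic connection, which induces $E$. The construction works in families. We write $\cA=P\times^G\fs$.

\begin{lemma}\label{lem:degree}
In Setup~\ref{setup:finite}, let $\cF\subseteq\cA$ be a nonzero $\nabla$-invariant subbundle. Then one of the following holds.
\begin{enumerate}
\item We have $\deg\cF\leq -n_0/m+eN$.
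\item We have $\deg\cF=0$, and at each of the $n_0$ points $b_i$ with monodromy in $\cC$, the $\fs$-component of the residue is not orthogonal to $\cF|_{b_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the flat frames, $\cF$ is given by a $\Gamma$-invariant subspace $U\subseteq\fs$.

Suppose first that $U$ is an ideal. Then $\cF=P\times^GU$ is self-dual via the Killing form, so it has degree zero. The $\fs$-components of the $A_\gamma$, for $\gamma\in\cC$, are conjugate under $\Gamma$ and generate $\fs$. Hence none of them lies in the proper ideal $U^\perp$, and (2) holds.

Suppose now that $U$ is not an ideal. Consider a branch point $b$ with local monodromy $\gamma$, and put $X=\ad A_\gamma$. This operator is Hermitian for the Hilbert--Schmidt inner product on $\fs$, and its eigenvalues lie in $(-1,1)$. In the frame~\eqref{eq:frame}, the fiber of $\cF$ at $z\neq0$ is $z^{-X}U$. Let $U_{\leq a}$ be the intersection of $U$ with the sum of the eigenspaces of $X$ of eigenvalue at most $a$, and define $U_{<a}$ similarly. Letting $z\to0$, we see that $\cF|_b$ is the associated graded space of this filtration. The trace of the residue on $\cF|_b$ is therefore
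\[ w_\gamma=\sum_a a\cdot\dim(U_{\leq a}/U_{<a}). \]
By the residue theorem, $-\deg\cF$ is the sum of these traces over all branch points. We always have $|w_\gamma|\leq N$, and $w_\gamma\in\frac1m\Z$ for $\gamma\in\cC$. To prove (1), it suffices to show that $w_\gamma>0$ for $\gamma\in\cC$.

For this we use the usual comparison between Hilbert--Mumford weights and the moment map. Choose an orthonormal basis of $U$ adapted to the filtration. A unit vector $v\in U_{\leq a}$ satisfies $(Xv,v)\leq a$, with equality only if $Xv=av$. So, if $p_U$ is the orthogonal projection onto $U$, then
\[ w_\gamma\geq\tr(p_U\circ\ad A_\gamma), \]
with equality only if $U$ is stable under $\ad A_\gamma$. The right-hand side is the same for all $\gamma\in\cC$, because $p_U$ commutes with $\Gamma$. The sum $\sum_{\gamma\in\cC}A_\gamma$ commutes with $\Gamma$, hence with each $A_\gamma$, so it is central in $\fg$. The right-hand side is thus zero. If $w_\gamma=0$ for one $\gamma\in\cC$, then by conjugation $U$ is stable under $\ad A_\gamma$ for all $\gamma\in\cC$. This makes $U$ an ideal, a contradiction.
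\end{proof}

We now specialize to simply branched covers. We take $\cH_{g,k}$ to parametrize covers of a fixed $\PP^1$. It is a smooth irreducible variety of dimension $n=2g+2k-2$ with a universal cover, and the branch points are local coordinates~\cite{Ful69}. All our loci are invariant under $\PGL_2$, so dividing by this group does not change codimensions.

\begin{defn}
Let $G_k$ be the group of Definition~\ref{def:G} for $\Gamma=S_k$, the regular representation, and the class of transpositions. Let $P_\pi$ be the $G_k$-bundle attached to the Galois closure of $\pi\in\cH_{g,k}$.
\end{defn}

For a transposition $\tau$ we have $A_\tau=(1-\tau)/4$. Thus $G_k$ lies in the unit group of $\C[S_k]$, it acts on every $V_\lambda$, and $E_\lambda=P_\pi\times^{G_k}V_\lambda$. Since $1$ is central, the derived Lie algebra $\fs_k$ of $G_k$ is that of the Lie algebra generated by the transpositions. By~\cite[Th\'eor\`eme~A]{Mar07}, its action on the $V_\lambda$ gives the isomorphism~\eqref{eq:marin}. Moreover, for $\lambda=\lambda'$ with $b$ boxes on the diagonal, the factor is orthogonal if $(k-b)/2$ is even and symplectic otherwise~\cite[Section~4.2]{Mar07}.

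\begin{example}
For $k=3,4,5,6$ the algebra $\fs_k$ is
\[ \mathfrak{sl}_2,\qquad\mathfrak{sl}_3\times\mathfrak{sl}_2,\qquad\mathfrak{sl}_4\times\mathfrak{sl}_5,\qquad\mathfrak{sl}_5\times\mathfrak{sl}_9\times\mathfrak{so}_{16}\times\mathfrak{sl}_5. \]
The first three match the ranks of the bundles in the classical parametrizations of covers of degree at most five. For $k=6$, the factors correspond to the Tschirnhausen bundle, the bundle of quadrics, the second syzygy bundle, and $E_{(3,3)}$.
\end{example}

\begin{lemma}\label{lem:class}
Let $\mu_\tau$ be the cocharacter $t\mapsto t^{2A_\tau}$. For every $\pi\in\cH_{g,k}$, the type of $P_\pi$ has class $-(g+k-1)[\mu_\tau]$ in $\pi_1(G_k)$.
\end{lemma}

\begin{proof}
The class is constant on the connected space $\cH_{g,k}$, so we may take a cover with monodromy $(\tau_1,\tau_1,\dots,\tau_{n/2},\tau_{n/2})$. Enclose the pairs of branch points $b,b'$ in disjoint discs. Outside the discs, a sheet of $Y$ gives a frame $f$. On the $j$th disc, a frame is $f\cdot\mu_{\tau_j}\bigl(\sqrt{(x-b)(x-b')}\bigr)$. The square root has winding number one along the boundary, and the $\mu_{\tau_j}$ are conjugate in $G_k$. Each disc thus contributes $-[\mu_\tau]$.
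\end{proof}

A dominant cocharacter in this class is called \emph{admissible}. To give one is to give, independently for each factor of~\eqref{eq:marin}, a dominant coweight in a prescribed coset of the coroot lattice. For a factor $\mathfrak{sl}(V_\lambda)$, this is an arbitrary splitting type with the rank and degree of $E_\lambda$.

\section{Isomonodromic deformations}\label{sec:iso}

We now bound the locus where the classifying map of an isomonodromic family is not smooth. Nothing is assumed about the monodromy until the last two theorems of the section.

\begin{setup}\label{setup:iso}
Let $H$ be the universal cover of the space of $n$-tuples $(b_1,\dots,b_n)$ of distinct points of $\C$. On $\PP^1\times H$ consider the divisors $D_i=\{x=b_i\}$ and $D_\infty=\{x=\infty\}$. Let $G$ be a connected reductive group whose derived Lie algebra $\fs$ has dimension $N\geq3$. Let $P$ be a holomorphic $G$-bundle on $\PP^1\times H$ with a flat connection $\nabla$, having at most logarithmic poles along these divisors. We put $\cA=P\times^G\fs$, and let $A_i\in H^0(D_i,\cA)$ be the $\fs$-component of the residue along $D_i$.
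\end{setup}

If a vector field $v$ is tangent to $D_i$, then $\nabla_v$ does not increase pole orders along $D_i$, and it acts on $\cA|_{D_i}$. Any other holomorphic vector field increases them by at most one. Taking the residue of the flatness equation gives
\begin{equation}\label{eq:horizontal}
\nabla_vA_i=0\qquad\text{for $v$ tangent to $D_i$.}
\end{equation}
The vector field
\[ \vartheta=\frac{\partial}{\partial x}+\sum_{i=1}^n\frac{\partial}{\partial b_i}, \]
which generates translations, is tangent to all the $D_i$ and to $D_\infty$. Hence $\nabla_\vartheta$ lifts the translation action to $\cA$, preserving the Killing form and the $A_i$.

\begin{defn}
Let $\Sigma\subseteq H$ be the set of points $h$ for which there is a nonzero $\psi\in H^0(\PP^1,\cA_h)$ with $\langle\psi(b_i),A_i\rangle=0$ for all $1\leq i\leq n$.
\end{defn}

By~\eqref{eq:horizontal}, each $A_i$ is either identically zero or nowhere zero. The sections of $\cA$ orthogonal to all the $A_i$ therefore form a locally free subsheaf $\cA'$, and $\Sigma$ is the locus where $h^0(\cA'_h)>0$. It is closed, analytic and translation invariant. It plays the role of the Petri locus.

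\begin{lemma}\label{lem:petri}
The classifying map $H\to\Bun_G$ is smooth outside $\Sigma$. If $P|_{D_\infty}$ carries a $\nabla$-invariant reduction to a Borel subgroup, the same is true of the map to the stack of $G$-bundles with a Borel reduction at $\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal B\subseteq\ad P_h$ be the sheaf of infinitesimal automorphisms of the bundle, together with its reduction if there is one. It contains $\ad P_h(-\infty)$. We must show that the Kodaira--Spencer map $T_hH\to H^1(\mathcal B)$ is surjective for $h\notin\Sigma$.

The connection lifts $\partial/\partial b_i$ to an invariant vector field on $P$ which preserves the reduction. This lift is regular except for a simple pole at $x=b_i$, whose coefficient is, up to sign, the residue of $\nabla$. The Kodaira--Spencer class of $\partial/\partial b_i$ is the coboundary of this principal part.

Extend the Killing form to a nondegenerate invariant form on the Lie algebra of $G$. By Serre duality, a linear form on $H^1(\mathcal B)$ is given by a section of $\ad P_h\otimes K_{\PP^1}(\infty)$. We write it as $\psi\,dx$ with $\psi\in H^0(\ad P_h(-\infty))$. The central component of $\psi$ is a constant that vanishes at $\infty$, so $\psi$ is a section of $\cA_h$. The value of the linear form on the class of $\partial/\partial b_i$ is $\pm\langle\psi(b_i),A_i\rangle$. If all these values vanish and $h\notin\Sigma$, then $\psi=0$.
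\end{proof}

The next proposition is the main step of the paper.

\begin{prop}\label{prop:key}
Let $Z$ be an irreducible component of $\Sigma$ of codimension $c$ in $H$, and set
\[ M=(c+1)\binom N2. \]
Then there are a point $h\in Z$ and a nonzero $\nabla$-invariant subbundle $\cF\subseteq\cA_h$ such that $\deg\cF\geq-M$ and
\[ \#\{i\ \mid\ A_i\text{ is not orthogonal to }\cF|_{b_i}\}\leq\deg\cF+M+c+N-1. \]
\end{prop}

\begin{proof}
Replace $Z$ by a small connected neighborhood of a general point. We may assume that $Z$ is smooth, that $h^0(\cA'_h)$ is constant on $Z$, and that there is a partition $\{1,\dots,n\}=B\sqcup J$, with $|J|=c$, such that the $b_j$ for $j\in B$ are coordinates on $Z$. From now on we work on $\PP^1\times Z$.

Let $v_j$, for $j\in B$, be the coordinate vector fields of $Z$. The field $v_j$ moves only $b_j$ and the points indexed by $J$. It is therefore tangent to $D_\infty$ and to $D_i$ for every $i\in B\setminus\{j\}$. The components of $\Sigma$ are translation invariant, so $\vartheta$ is tangent to $\PP^1\times Z$, where
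\begin{equation}\label{eq:theta}
\vartheta=\frac{\partial}{\partial x}+\sum_{j\in B}v_j.
\end{equation}
By flatness, the operators $\nabla_\vartheta$ and $\nabla_{v_j}$ all commute.

Choose a nonzero holomorphic family of sections of $\cA'$ over a hypersurface in $Z$ transverse to the translations, and extend it by translation. After shrinking $Z$, this gives a nonzero $\psi\in H^0(\PP^1\times Z,\cA')$ with $\nabla_\vartheta\psi=0$. For a multi-index $\alpha\in\Z_{\geq0}^B$, put
\[ \psi_\alpha=\prod_{j\in B}\nabla_{v_j}^{\alpha_j}\,\psi. \]
These meromorphic sections of $\cA$ have the following properties.
\begin{enumerate}
\item[(a)] $\nabla_\vartheta\psi_\alpha=0$.
\item[(b)] The polar divisor of $\psi_\alpha$ is at most $|\alpha|\sum_{i\in J}D_i+\sum_{j\in B}\alpha_jD_j$. This divisor has degree $(c+1)|\alpha|$ on each fiber.
\item[(c)] If $i\in B$ and $\alpha_i=0$, then $\langle\psi_\alpha,A_i\rangle=0$ on $D_i$.
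\end{enumerate}
Indeed, (a) follows from commutativity and (b) from the tangency of the $v_j$. For (c), all the vector fields involved are tangent to $D_i$, so we may differentiate the identity $\langle\psi,A_i\rangle=0$ on $D_i$ and use~\eqref{eq:horizontal}.

We now select some of the $\psi_\alpha$, taking spans over the field of meromorphic functions on $\PP^1\times Z$. Start with $\phi_0=\psi$. If the span of $\phi_0,\dots,\phi_{s-1}$ is not stable under all the $\nabla_{v_j}$, then by the Leibniz rule some $\nabla_{v_j}\phi_l$ with $l<s$ lies outside it, and we call this section $\phi_s$. The process ends with independent sections $\phi_0,\dots,\phi_{r-1}$, where $1\leq r\leq N$. Each $\phi_s$ equals $\psi_\alpha$ for some $|\alpha|\leq s$, and at most $r-1$ indices $j\in B$ have been used. Let $I$ consist of these indices together with $J$, so that $|I|\leq c+N-1$.

The span of the $\phi_s$ is stable under the $\nabla_{v_j}$ by construction, and under $\nabla_\vartheta$ by (a). By~\eqref{eq:theta}, it is stable under $\nabla_{\partial/\partial x}$. In terms of $\omega=\phi_0\wedge\dots\wedge\phi_{r-1}$, this says that $\omega\wedge\nabla_{\partial/\partial x}\phi_s=0$ for all $s$. Choose $h\in Z$ such that the restriction $\omega_h$ to $\PP^1\times\{h\}$ is nonzero. Then the $\phi_s$ generically span a $\nabla$-invariant subbundle $\cF\subseteq\cA_h$ of rank $r$.

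By (b), $\omega_h$ is a nonzero regular section of $(\det\cF)(R)$, where $R$ is an effective divisor supported on the $b_i$ with $i\in I$, and
\[ \deg R\leq(c+1)\bigl(0+1+\dots+(r-1)\bigr)\leq M. \]
Hence $\deg\cF\geq-M$, and this section has at most $\deg\cF+M$ zeros. If $i\notin I$ and $b_i$ is not one of the zeros, then the $\phi_s(b_i)$ form a basis of $\cF|_{b_i}$, and $A_i$ is orthogonal to it by (c). This gives the second inequality.
\end{proof}

A cover as in Setup~\ref{setup:finite} extends to a family over the contractible space $H$, and the frames~\eqref{eq:frame} put us in Setup~\ref{setup:iso}.

\begin{theorem}\label{thm:finite}
For the family of $G$-bundles arising from Setup~\ref{setup:finite}, with $\fs\neq0$, the codimension $c$ of any component of $\Sigma$ satisfies
\[ n_0\leq m\left((c+1)\binom N2+eN\right). \]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:degree} to the subbundle $\cF$ of Proposition~\ref{prop:key}. In case (1) we obtain $-M\leq-n_0/m+eN$, which is the claim. In case (2) we obtain $n_0\leq M+c+N-1$. Since $N\geq3$, we have $M\geq(c+1)N\geq c+N$, and so $n_0\leq2M\leq mM$.
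\end{proof}

By Malgrange~\cite{Mal83}, a logarithmic connection on $\PP^1$ with $n$ finite poles extends to a flat logarithmic connection on $\PP^1\times H$, its universal isomonodromic deformation.

\begin{theorem}\label{thm:dense}
Suppose that the connection has rank $r\geq2$, that its residues at the $n$ finite poles are not scalar, and that its monodromy is Zariski dense in $\PGL_r$. Then $H\to\Bun_{\GL_r}$ is smooth outside an analytic subset of codimension at least $\frac{2n}{r^2(r^2-1)}-1$.
\end{theorem}

\begin{proof}
The monodromy acts irreducibly on $\mathfrak{sl}_r$, so the subbundle of Proposition~\ref{prop:key} is all of $\cA_h$. It has degree zero, and no $A_i$ is orthogonal to it. Hence $n\leq M+c+N-1\leq(c+1)\binom{N+1}2$ with $N=r^2-1$. We conclude by Lemma~\ref{lem:petri}.
\end{proof}

\section{Dimension results}\label{sec:dim}

We return to the Hurwitz space. We give $\cH^\mu_{g,k}$ the scheme structure pulled back from $\Bun_{G_k}$, and write $\cH^{\geq\mu}_{g,k}$ for the closed locus of covers of type at least $\mu$.

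\begin{theorem}\label{thm:main}
The morphism $\cH_{g,k}\to\Bun_{G_k}$ is smooth outside a closed subset of codimension greater than $c(g,k)$. If $u(\mu)\leq c(g,k)$, then $\cH^{\geq\mu}_{g,k}$ is the closure of $\cH^\mu_{g,k}$, and every irreducible component of $\cH^\mu_{g,k}$ is generically smooth of codimension $u(\mu)$.
\end{theorem}

\begin{proof}
Near a given cover, choose the coordinate $x$ so that $\infty$ is not a branch point. Then $\cH_{g,k}$ is locally isomorphic to $H$, and by Lemma~\ref{lem:petri} the non-smooth locus is contained in $\Sigma$. Theorem~\ref{thm:finite} applies with $m=2$, $n_0=n$ and $e=0$. It shows that a component of $\Sigma$ of codimension $c$ satisfies
\[ n\leq(c+1)N_k(N_k-1), \]
and hence $c>c(g,k)$.

The locus $\cH^{\geq\mu}_{g,k}$ is the preimage of an irreducible closed substack of codimension $u(\mu)$ in a smooth stack. Each of its components therefore has codimension at most $u(\mu)$. If $u(\mu)\leq c(g,k)$, the classifying map is smooth at the generic point of each component. That point then has type exactly $\mu$, and $\cH^\mu_{g,k}$ is smooth of codimension $u(\mu)$ there.
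\end{proof}

We translate this into the language of the relative canonical resolution. Put $\lambda_0=(k-1,1)$, so that $\pi_*\OO_C=\OO\oplus E_{\lambda_0}$, and let $F_0=E_{\lambda_0}^\vee$ be the Tschirnhausen bundle. For $1\leq i\leq k-3$, let $F_i$ be the $i$th syzygy bundle, which has rank $\frac{i(k-2-i)}{k-1}\binom k{i+1}$. By~\cite[Theorem~3]{CVZ23}, it has the splitting type of $E_{\lambda_i}^\vee$, where $\lambda_i=(k-i-1,2,1^{i-1})$. For these $i$, the partition $\lambda_i$ is not a hook and $\lambda_i'=\lambda_{k-2-i}$, which reflects the self-duality of the resolution.

\begin{cor}\label{cor:joint}
For $0\leq i\leq(k-3)/2$, let $\vec e_i$ be a splitting type with the rank and degree of $F_i$. If $\sum_iu(\vec e_i)\leq c(g,k)$, then every irreducible component of
\[ \{\pi\in\cH_{g,k}\ \mid\ F_i\cong\OO(\vec e_i)\text{ for all }0\leq i\leq(k-3)/2\} \]
has codimension exactly $\sum_iu(\vec e_i)$. The same holds for any subset of the indices.
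\end{cor}

\begin{proof}
These $\lambda_i$ index distinct special linear factors of~\eqref{eq:marin}. So $\ad P_\pi$ surjects onto the direct sum of the bundles of traceless endomorphisms of the $E_{\lambda_i}$. As $H^1(\OO_{\PP^1})=0$, the map $\Bun_{G_k}\to\prod_i\Bun_{\GL(V_{\lambda_i})}$ is smooth. We conclude as in Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:balanced}
If $2g+2k-2\geq N_k^2$, then all syzygy bundles of a general cover in $\cH_{g,k}$ are balanced.
\end{cor}

\begin{proof}
The classifying map is generically smooth, so the general type $\mu$ has $u(\mu)=0$. In the standard representation of a special linear or symplectic algebra, any two distinct weights differ by a root. The corresponding bundles are therefore balanced, and by self-duality of the resolution this leaves only the case where $\lambda_i=\lambda_i'$ gives a factor $\mathfrak{so}_{2l}$.

In that case $i=(k-2)/2$ is even, so the rank $2l=\frac{i^2}{k-1}\binom k{i+1}$ is divisible by four. The dominant coweights of $\mathfrak{so}_{2l}$ with $u=0$ are
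\[ 0,\qquad(\tfrac12,\dots,\tfrac12,\pm\tfrac12),\qquad(1,0,\dots,0), \]
and only the last is unbalanced. A transposition has trace zero on $V_{\lambda_i}$, so $\mu_\tau$ projects to a coweight with all entries $\pm\frac12$. Since $l$ is even, twice this coweight lies in the coroot lattice. Lemma~\ref{lem:class} now excludes $(1,0,\dots,0)$.
\end{proof}

\section{Low codimension existence}\label{sec:exist}

By Theorem~\ref{thm:main}, a type of small codimension occurs as soon as some larger type does. It is thus enough to find one cover that is very unbalanced in every factor of~\eqref{eq:marin}. We use nodal curves on Hirzebruch surfaces. Put $K=\binom k2$ and $a=\lceil n/(2K)\rceil$.

\begin{lemma}\label{lem:unbalanced}
There is a cover in $\cH_{g,k}$ such that, for every $\lambda$ other than $(k)$ and $(1^k)$, the largest degree of a summand of $E_\lambda$ exceeds the slope of $E_\lambda$ by at least $a/2-K$.
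\end{lemma}

\begin{proof}
Let $y$ be the fiber coordinate on the total space of $\OO(a)$, and let $p_1,\dots,p_k$ be general sections of $\OO(a)$. The curve $\prod_i(y-p_i)=0$ has $aK\geq n/2$ nodes, lying in distinct fibers. Consider the perturbations of its equation by
\[ \sum_{i<j}f_{ij}\prod_{l\neq i,j}(y-p_l),\qquad f_{ij}\in H^0(\OO(2a)). \]
The term indexed by $(i,j)$ takes arbitrary values at the $a$ nodes where $y=p_i=p_j$, and vanishes at all other nodes. The nodes can therefore be smoothed independently. Smooth exactly $n/2=g+k-1$ of them, chosen so as to connect the $k$ components. Each contributes two simple branch points, so the normalization of the resulting curve is a cover in $\cH_{g,k}$.

On its Galois closure, the conjugates of $y$ are distinct sections $y_1,\dots,y_k$ of $q^*\OO(a)$, permuted by $S_k$. Let $r$ and $s$ be the numbers of pairs of boxes of $\lambda$ that share a row and a column, respectively. The Specht polynomials of shape $\lambda$ are products of $s$ differences $y_i-y_j$. They are nonzero on $Y$, so they span a copy of $V_\lambda$ in $H^0(q^*\OO(as))$. Hence $E_\lambda$ has a summand of degree at least $-as$.

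The sum of all transpositions acts on $V_\lambda$ by the scalar $r-s$. By the residue theorem, $E_\lambda$ thus has slope $-\frac n{4K}(K-r+s)$. Since $\frac n{2K}>a-1$, the difference in question is at least
\[ -as+\frac{a-1}2(K-r+s)\geq\frac a2(K-r-s)-K. \]
Finally $K-r-s\geq1$, because $\lambda$ has two boxes that share neither a row nor a column.
\end{proof}

\begin{theorem}\label{thm:existence}
For each $k\geq3$ there is a constant $C_k$ with the following property. If $\mu$ is admissible and $g\geq C_k(u(\mu)+1)$, then $\cH^\mu_{g,k}$ is nonempty of pure codimension $u(\mu)$.
\end{theorem}

\begin{proof}
Let $\nu$ be the type of the cover in Lemma~\ref{lem:unbalanced}. By Lemma~\ref{lem:class}, $\nu-\mu$ lies in the coroot lattice. Its coefficients in the basis of simple coroots are the numbers $\langle\varpi,\nu-\mu\rangle$, where $\varpi$ runs over the fundamental weights of the simple factors of $\fs_k$.

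Let $\varpi$ belong to the factor indexed by $\lambda$. It is a combination of all the simple roots of that factor with strictly positive coefficients. On the dominant chamber it is therefore at least a fixed positive multiple of the highest weight of $V_\lambda$. The value of this highest weight on $\nu$ is the difference estimated in Lemma~\ref{lem:unbalanced}. On the other hand, $\langle\alpha,\mu\rangle\leq u(\mu)+1$ for each simple root $\alpha$. So there are constants $c_1,c_2>0$, depending only on $k$, with
\[ \langle\varpi,\nu\rangle\geq c_1(a/2-K)\qquad\text{and}\qquad\langle\varpi,\mu\rangle\leq c_2(u(\mu)+1). \]
As $a\geq g/K$, for $C_k$ large enough we have both $\nu\geq\mu$ and $u(\mu)\leq c(g,k)$. Then $\cH^{\geq\mu}_{g,k}$ is nonempty, and Theorem~\ref{thm:main} gives the result.
\end{proof}

In particular, the locus in Corollary~\ref{cor:joint} is nonempty when $g\geq C_k(\sum_iu(\vec e_i)+1)$. Indeed, we can complete the $\vec e_i$ to an admissible $\mu$ by taking the coweight with $u=0$ in each remaining factor.

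\section{Totally ramified covers and Weierstrass semigroups}\label{sec:weier}

We now allow a totally ramified point over $\infty$, and use the pointed form of Lemma~\ref{lem:petri}. Let $S$ be a numerical semigroup of genus $g$ with smallest positive element $k$. Let $w_1<\dots<w_{k-1}$ be the smallest elements of $S$ in the nonzero residue classes modulo $k$, and set
\[ u(S)=\sum_{i<j}\left\lfloor\frac{w_j-w_i}k\right\rfloor. \]
The minimal generators of $S$ are among $k,w_1,\dots,w_{k-1}$. There are $g-k+1$ gaps larger than $k$, and $\sum_{j>i}\lfloor(w_j-w_i)/k\rfloor$ gaps larger than $w_i$. Hence
\begin{equation}\label{eq:ewt}
\ewt(S)\leq g-k+1+u(S).
\end{equation}

A pointed curve $(C,p)\in\M^S_{g,1}$ has a function $\pi\colon C\to\PP^1$ with polar divisor $kp$, unique up to affine transformations. Let $E\subseteq\pi_*\OO_C$ be the trace-zero summand. The order of vanishing at $p$ defines a complete flag in $E|_\infty$.

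\begin{lemma}\label{lem:flag}
The isomorphism class of $E$ with its flag depends only on $S$. It has codimension $u(S)$ in the stack of rank $k-1$ bundles with a complete flag at $\infty$.
\end{lemma}

\begin{proof}
Choose functions $f_i$ regular away from $p$, with pole orders $w_i$. Subtracting $\frac1k$ times the trace does not change the pole order, so we may assume that they have trace zero. Since the $w_i$ are distinct modulo $k$, no cancellation of poles occurs in a $\C[x]$-linear combination of the $f_i$. They form a basis of $E$ over $\C[x]$, and split $E$ with its flag into line bundles, in a way determined by the $w_i$.

A map $f_i\mapsto h(x)f_j$ is regular at $\infty$ and preserves the flag if and only if $k\deg h+w_j\leq w_i$. The sheaf of endomorphisms preserving the flag is thus $\bigoplus_{i,j}\OO(\lfloor(w_i-w_j)/k\rfloor)$. Its $h^1$, which is the codimension in question, equals $u(S)$.
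\end{proof}

\begin{theorem}\label{thm:pflueger}
Suppose that $g\geq k^5/2$. If $\M^S_{g,1}$ has a component of codimension less than $g$ in $\M_{g,1}$, then all its components have codimension exactly $\ewt(S)$.
\end{theorem}

\begin{proof}
For $k=2$ the stratum parametrizes hyperelliptic Weierstrass points and has codimension $g-1=\ewt(S)$. Assume $k\geq3$. By~\cite[Theorem~1.2]{Pfl18}, all components have codimension at most $\ewt(S)$. It suffices to show that a component $X$ of codimension less than $g$ has codimension at least $\ewt(S)$. For then $\ewt(S)<g$, and the same conclusion applies to every component.

Let $n$ be the number of finite branch points of $\pi$ at a general point of $X$. The total ramification over $\C$ is $2g+k-1$, and we put $d=2g+k-1-n\geq0$. The covers coming from nearby points of $X$, together with their affine transformations, form a locally closed analytic subset $Z\subseteq H$ of dimension $\dim X+2\geq2g+1$. Its codimension $c$ satisfies
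\begin{equation}\label{eq:cd}
\codim X=g-k+1+d+c,\qquad\text{so}\qquad c+d\leq k-2.
\end{equation}
At most $d$ finite branch points fail to be simple. The number of simple ones is therefore
\[ n_0\geq n-d\geq2g-k+3. \]

We claim that the monodromy group is $S_k$. It contains a transposition, so it is enough to prove that it is primitive. Suppose that $\pi$ factors as $C\to C'\to\PP^1$, with maps of degrees $k''\geq2$ and $k'\geq2$. By minimality of $k$, the numbers $1,\dots,k'-1$ are gaps at the image of $p$, so $C'$ has genus at least $k'-1$. The total ramification of $C'$ over $\C$ is then at least $3(k'-1)$. A branch point over which $C'$ has ramification $r\geq1$ has ramification at least $k''r$ in $C$. It contributes at least $k''r-1\geq(k''-1)r$ to $d$. We obtain
\[ d\geq3(k'-1)(k''-1)\geq k'k''-1=k-1, \]
where the second inequality is equivalent to $(2k'-3)(2k''-3)\geq1$. This contradicts~\eqref{eq:cd} and proves the claim.

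Apply Definition~\ref{def:G} to the standard representation of $S_k$ and the class of transpositions. The Lie algebra $\fg$ contains $\mathfrak{sl}_{k-1}$ by~\eqref{eq:marin}, and $A_\tau$ has nonzero trace, so $G=\GL_{k-1}$. The Galois closure of $\pi$ thus satisfies Setup~\ref{setup:finite}, with $m=2$, $e\leq d+1$ and $N=(k-1)^2-1$, and the associated vector bundle is $E$. If $Z$ were contained in $\Sigma$, then Theorem~\ref{thm:finite} and~\eqref{eq:cd} would give
\[ 2g-k+3\leq n_0\leq(c+1)N(N-1)+2(d+1)N\leq(k-1)N(N+1)<(k-1)^5. \]
This is impossible, as $2g\geq k^5$.

So $Z$ has a point outside $\Sigma$. The residue of $E$ at $\infty$ has the distinct eigenvalues $\frac1k,\dots,\frac{k-1}k$, and the flag consists of sums of its eigenspaces. Hence the flag is $\nabla$-invariant. By Lemma~\ref{lem:petri}, the classifying map of the flagged bundle is smooth at our point. By Lemma~\ref{lem:flag}, it sends $Z$ into a substack of codimension $u(S)$, so $c\geq u(S)$. Combining this with~\eqref{eq:cd} and~\eqref{eq:ewt}, we conclude that
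\[ \codim X\geq g-k+1+u(S)\geq\ewt(S).\qedhere \]
\end{proof}

\end{document}
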